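\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corolletter}[thmletter]{Corollary}

\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title[Profinite rigidity of one-relator groups with torsion]{Profinite rigidity and outer automorphisms of one-relator groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20E18, 20F28, secondary 20F05, 20F65, 20F67}
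\keywords{One-relator groups, Outer automorphism groups, Profinite rigidity}

\begin{abstract}
Let $G$ be a one-relator group with torsion which does not split over a virtually cyclic subgroup. We prove that every embedding of $\wh G$ into the profinite completion of a one-relator group with torsion is conjugate to an embedding of the discrete groups. It follows that $\out(\wh G)=\out(G)$, and that the finite quotients of $G$ distinguish it from every other residually finite one-relator group.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{one-relator group with torsion} we mean a group $G=\langle x_1,\dots,x_r; R^n\rangle$ where $r\geq2$, $n\geq2$, and the non-empty word $R$ is cyclically reduced and not a proper power. We call $G$ \emph{rigid} if it does not split over a virtually cyclic (possibly finite) subgroup, and we write $\wh G$ for its profinite completion.

In this paper we show that a rigid group $G$, together with its outer automorphisms, can be recovered from $\wh G$. Rigidity is the typical case. By a criterion of Champetier \cite{Ch}, the boundary $\partial G$ is a Menger curve, and so $G$ is rigid, if the presentation is $C'(1/12)$ and every reduced word of length $12$ occurs in $R$. For fixed $r$ and $n$, this holds for a proportion of words $R$ tending to $1$ with the length.

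\p{One-relator groups with torsion}
The isomorphisms between these groups have been studied for a long time. Pride solved the isomorphism problem when $r=2$ \cite{Pr}, and Logan then classified the groups $\out(G)$ in that case \cite{Lo} (see also \cite{GKL}). For arbitrary $r$ the groups are hyperbolic, so the algorithms of Dahmani--Guirardel apply \cite{DG}. Wise proved that they are residually finite \cite{Wi}, which raises the question of how much of this theory is visible in their finite quotients. Do these quotients determine $G$? Does $\wh G$ have automorphisms which $G$ does not?

\p{Main theorem}
We answer both questions for rigid groups, in every rank and for every exponent.

\begin{thmletter}\label{thm:A}
Let $G$ and $G'$ be one-relator groups with torsion, with $G$ rigid, and let $\phi:\wh G\to\wh{G'}$ be a continuous injective homomorphism. Then there is a unique coset $gG'\in\wh{G'}/G'$ such that $\phi(G)\leq gG'g^{-1}$. If $\phi$ is an isomorphism then $\phi(G)=gG'g^{-1}$.
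\end{thmletter}

\begin{corolletter}\label{cor:B}
Let $G$ be a rigid one-relator group with torsion.
\begin{enumerate}
\item The natural map $\out(G)\to\out(\wh G)$ is an isomorphism of finite groups. If $G$ has two generators then $\out(\wh G)$ embeds in the dihedral group of order $8$ or of order $12$.
\item Every residually finite one-relator group with the same finite quotients as $G$ is isomorphic to $G$.
\end{enumerate}
\end{corolletter}

Part (1) fails whenever $\out(G)$ is infinite, because $\out(\wh G)$ is profinite and so cannot be countably infinite. We do not know whether part (2) holds without rigidity. The following result does not need that hypothesis.

\begin{thmletter}\label{thm:C}
Let $G$ and $G'$ be one-relator groups with torsion and let $\phi:\wh G\to\wh{G'}$ be an isomorphism. There is a bijection between the conjugacy classes of finitely generated one-ended subgroups of $G$ and of $G'$, under which $H$ corresponds to $H'$ exactly when $\phi(\ol H)$ is conjugate to $\ol{H'}$.
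\end{thmletter}

\p{Previous results}
Bridson--Conder--Reid distinguished Fuchsian groups, such as $\langle a,b;[a,b]^n\rangle$, from each other by their finite quotients \cite{BCR}. The closest analogue of Corollary~\ref{cor:B} is Xu's theorem on profinite isomorphisms between lattices in $\mathrm{PSL}(2,\mathbb C)$ \cite{Xu}. Profinite rigidity for such lattices relies on virtual fibring over the circle, which is impossible here because our groups have negative Euler characteristic. The related problem of recovering a word $R$ from its position in a free profinite group is studied in \cite{HMP,AF}. There the relator is marked, whereas in Theorem~\ref{thm:A} nothing is marked.

Several of our tools adapt earlier ideas. The orders of Section~\ref{sec:chains} are finite models of the stackings of Louder--Wilton \cite{LW} and the bislim structures of Helfer--Wise \cite{HeW}, and Proposition~\ref{prop:finite}(2) is a profinite form of their $w$-cycles inequality. Free splittings are detected profinitely for free groups in \cite{GJ} and for graphs of free groups with cyclic edge groups in \cite{JSZ}. Section~\ref{sec:ends} does this for our groups, by combining a linear form of M.~Hall's theorem (compare \cite{RR}) with a linear form of Dehn filling (compare \cite{AGM}). Cutting along sparse hyperplanes to find one-ended subgroups, as we do in Section~\ref{sec:rigid}, is an idea of Wilton \cite{Wil}.

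\p{Overview of the paper}
The difficulty is to show that a given closed subgroup of $\wh{G'}$ comes from a discrete one. Our main new tool is Proposition~\ref{prop:finite}: a cup product argument shows that profinite $2$-cycles of finitely generated closed subgroups have finite support.

Section~\ref{sec:sep} collects facts about separability. Section~\ref{sec:chains} proves Proposition~\ref{prop:finite}, and Section~\ref{sec:tame} deduces that closed subgroups which are cohomologically one-ended come from discrete subgroups. Section~\ref{sec:ends} verifies this cohomological condition for the closures of one-ended subgroups. Section~\ref{sec:rigid} shows that a rigid group has very many one-ended subgroups. Theorem~\ref{thm:A} is proved in Section~\ref{sec:proof}, and Corollary~\ref{cor:B} and Theorem~\ref{thm:C} in Section~\ref{sec:app}.

\section{Separability}\label{sec:sep}

In this section $G$ is any one-relator group with torsion, and a bar denotes closure in $\wh G$. A statement holds for \emph{deep} $N$ if it holds for all finite-index normal subgroups $N$ of $G$ contained in some fixed one. We use the following known results.

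\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}
\item $G$ is hyperbolic \cite{Ne}, and is virtually the fundamental group of a compact special cube complex \cite{Wi}.
\item Every finitely generated subgroup of $G$ is quasiconvex \cite{Li2}.
\item Every product $A_1\cdots A_m$ of finitely generated subgroups is closed in the profinite topology of $G$ \cite{HW,Mi}.
\item If $\{A,B\}$ is a malnormal family of finitely generated subgroups of a torsion-free finite-index subgroup $N$, then $\ol A\cap g\ol Bg^{-1}=1$ for all $g\in\ol N$ \cite[Section~3]{WZ}.
\item There is a finite chain of subgroups, starting with $G$ and ending with a virtually free group, in which each term is an HNN-extension of the next over finitely generated free subgroups \cite{Li1}.
\end{enumerate}
\end{proposition}

Let $A,B\leq G$ be finitely generated. By (3), $\ol A\cong\wh A$ and $\ol A\cap G=A$. By (2), $A\cap B$ is finitely generated, and $A\cap fBf^{-1}$ is infinite for only finitely many double cosets $AfB$. Taking $B=A$ and separating these double cosets, other than $A$, from $1$, we see that $A\cap N$ is malnormal in $N$ for deep $N$.

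\begin{lemma}\label{lem:approx}
Let $A_1,\dots,A_m\leq G$ be finitely generated and let $f_i\in G$. Every solution of $y_1f_1\cdots y_mf_m=1$ with $y_i\in\ol{A_i}$ is a limit of solutions with $y_i\in A_i$. In particular, $\ol{A_1}\cap\ol{A_2}=\ol{A_1\cap A_2}$.
\end{lemma}

\begin{proof}
Given $N$, choose $a_i\in A_i$ with $y_i\in a_i\ol{(A_i\cap N)}$. The set $\prod_i a_i(A_i\cap N)f_i$ is closed in $G$ and has $1$ in its closure. So it contains $1$.
\end{proof}

We call a closed subgroup of $\wh G$ \emph{tame} if it is conjugate to the closure of a finitely generated subgroup of $G$.

\begin{lemma}\label{lem:coset}
Let $A,B\leq G$ be finitely generated and $g\in\wh G$. If $\ol A\cap g\ol Bg^{-1}$ is infinite then $g\in\ol A\,G\,\ol B$. Consequently, if finitely many tame subgroups have infinite intersection then this intersection is tame.
\end{lemma}

\begin{proof}
Let $F$ be a finite set representing the double cosets $AfB$ with $A\cap fBf^{-1}$ infinite, and suppose that $g\notin\ol AF\ol B$. For deep $N$ the coset $g\ol N$ misses $\ol AF\ol B$. If $g_0\in G\cap g\ol N$, it follows that $\{A\cap N,\ g_0Bg_0^{-1}\cap N\}$ is a malnormal family in $N$. By Proposition~\ref{prop:known}(4), $\ol A\cap g\ol Bg^{-1}$ meets $\ol N$ trivially, so it is finite. For the last statement, if $g\in\ol Af\ol B$ then $\ol A\cap g\ol Bg^{-1}$ is conjugate to $\ol{A\cap fBf^{-1}}$, by Lemma~\ref{lem:approx}.
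\end{proof}

\begin{lemma}\label{lem:helly}
Let $K_1,K_2,K_3$ be tame subgroups with infinite pairwise intersections. There is $z\in\wh G$ such that each $z^{-1}K_iz$ is the closure of a finitely generated subgroup of $G$.
\end{lemma}

\begin{proof}
Write $K_i=g_i\ol{A_i}g_i^{-1}$, with indices modulo $3$. By Lemma~\ref{lem:coset} there are $p_i\in g_i\ol{A_i}$ and $f_i\in G$ with $p_if_i\in g_{i+1}\ol{A_{i+1}}$. After a conjugation, $p_1=1$. The elements $y_{i+1}=(p_if_i)^{-1}p_{i+1}\in\ol{A_{i+1}}$ satisfy $y_1f_1y_2f_2y_3f_3=1$, and the cosets $g_i\ol{A_i}$ are $\ol{A_1}$, $f_1\ol{A_2}$ and $f_1y_2f_2\ol{A_3}$.

Approximate $(y_i)$ by solutions $(a_i)$ with $a_i\in A_i$. The quasiconvex sets $A_1$, $f_1A_2$ and $f_1a_2f_2A_3$ are pairwise within distance $\max|f_i|$. As triangles are thin, there is a finite set $F\subset G$, independent of $(a_i)$, such that $A_1F\cap f_1A_2F\cap f_1a_2f_2A_3F$ is non-empty. By compactness there is $z\in\bigcap_ig_i\ol{A_i}F$, and this element is as required.
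\end{proof}

\section{Profinite $2$-cycles have finite support}\label{sec:chains}

In this section we prove Proposition~\ref{prop:finite}. From now on all coefficients lie in $k=\mathbb F_2$.

Let $G$ be a one-relator group with torsion and put $C=\langle R\rangle$. If no generator occurs twice in $R$ then $R$ is primitive. So, after a change of basis, we may assume that some generator $x$ occurs at least twice. Let $\wt X$ be the Cayley graph with one $2$-cell, labelled $R^n$, for each coset $gC$. This complex is simply connected. We use the word \emph{cell} for $2$-cells. Weinbaum's theorem says that no proper non-empty subword of a cyclically reduced relator is trivial in the one-relator group \cite{We}, so closed cells embed in $\wt X$.

Fix a torsion-free normal subgroup $G_0$ of finite index such that closed cells embed in $G_0\backslash\wt X$. For an open subgroup $U\leq\ol{G_0}$ write $X_U=(U\cap G)\backslash\wt X$, and write $X_N$ for $X_{\ol N}$. The inverse limit of these finite complexes is a profinite complex $\wh X$, on which $\ol{G_0}$ acts freely.

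Suppose that the cells of $X_N$ are totally ordered. We call a cell $\ell$ \emph{good} if it has four edges $e_\ell,f_\ell,e'_\ell,f'_\ell$, in this cyclic order, such that $\ell$ is the highest cell containing $e_\ell$ or $e'_\ell$, and the lowest cell containing $f_\ell$ or $f'_\ell$. Otherwise $\ell$ is \emph{bad}.

\begin{lemma}\label{lem:order}
Let $\epsilon>0$. For deep $N$, the cells of $X_N$ can be ordered so that the proportion of bad cells is less than $\epsilon$.
\end{lemma}

\begin{proof}
For an occurrence $s$ of $x^{\pm1}$ in $R$, let $p_s$ be the prefix of $R$ ending just before $s$ if the exponent is $1$, and just after $s$ if it is $-1$. The cells containing the edge from $v$ to $vx$ are the cosets $vp_s^{-1}C$. So the cells which meet $gC$ along an edge in position $s$ are the cosets $gR^ip_sp_{s'}^{-1}C$ with $s'\neq s$.

Let $D_0=\{p_sp_{s'}^{-1}:s\neq s'\}$. Each element of $D_0$ is non-trivial in $\langle x_1,\dots,x_r;R\rangle$ by Weinbaum's theorem, and this group is locally indicable \cite{Br}. Hence, if $D_j\subset D_0$ is non-empty, the group $A_j=\langle R,D_j\rangle\leq G$ has an epimorphism $\chi_j:A_j\to\Z$ killing $R$. Put $D_{j+1}=D_j\cap\ker\chi_j$. This is smaller than $D_j$, so $D_J$ is empty for some $J$.

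Write $s\prec s'$ if the first non-zero term of $\chi_0(d),\chi_1(d),\dots$ is positive, where $d=p_sp_{s'}^{-1}$. This is a total order, because $(p_sp_{s'}^{-1})(p_{s'}p_{s''}^{-1})=p_sp_{s''}^{-1}$. Let $s^+$ and $s^-$ be its greatest and least elements. They are distinct.

Fix an integer $M>0$. For deep $N$ we have $\chi_j(A_j\cap N)\subset M\Z$ for all $j$. So there are functions $h_j:G/N\to\{0,\dots,M-1\}$ with
\[
h_j(ga)\equiv h_j(g)+\chi_j(a)\pmod M\qquad(a\in A_j).
\]
Each $h_j$ is equidistributed and is constant on the cosets of $C$. Order the cells lexicographically by $(h_0,\dots,h_{J-1})$, breaking ties arbitrarily.

Let $L$ bound all the numbers $|\chi_j(d)|$, $d\in D_j$, and suppose that $L\leq h_j(\ell)<M-L$ for all $j$. Then the neighbours of $\ell$ along its $n$ edges in position $s^+$ are lower than $\ell$, and its neighbours along its $n$ edges in position $s^-$ are higher. These edges alternate and $n\geq2$, so $\ell$ is good. The remaining cells have proportion at most $2JL/M$.
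\end{proof}

Let $K\leq\ol{G_0}$ be closed and put $Y=K\backslash\wh X=\varprojlim_{U\geq K}X_U$. \emph{Chains} on $Y$ are elements of the inverse limit of the chain groups of the $X_U$, and \emph{cochains} are elements of the direct limit of the cochain groups. Thus $H^1(Y)=\operatorname{Hom}(K,k)$. A union of closed cells is \emph{full} if each of its edges lies in at least two of its cells.

\begin{proposition}\label{prop:finite}
Suppose that $K$ is topologically generated by $d$ elements.
\begin{enumerate}
\item If the boundary of a $2$-chain $z$ on $Y$ is a sum of $q$ edges, then $z$ is a sum of at most $d+q$ cells.
\item Every finite full subcomplex $Z$ of $Y$ has at most $d$ cells.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an open subgroup $U$ with $K\leq U\leq\ol{G_0}$. Choose $N$ with $\ol N\leq U$, and an order as in Lemma~\ref{lem:order}. Let $m$ be the degree of $X_N\to X_U$ and let $b$ be the number of bad cells. We can make $b/m$ as small as we wish. Let $Y'\to Y$ be the pullback of the covering $X_N\to X_U$. Its components correspond to open subgroups of $K$ whose indices sum to $m$, so
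\begin{equation}\label{eq:H1}
\dim H^1(Y')\leq md.
\end{equation}

For each good cell $\ell$ define $1$-cochains on $X_N$ of the form
\[
\alpha_\ell=e_\ell+e'_\ell+\sum_{\ell'<\ell}c_{\ell'}e_{\ell'},\qquad
\beta_\ell=f_\ell+f'_\ell+\sum_{\ell'>\ell}c'_{\ell'}f_{\ell'},
\]
where the sums are over good cells. We choose the coefficients one at a time, moving away from $\ell$ in the order, so that $\delta\alpha_\ell$ and $\delta\beta_\ell$ vanish on all good cells. Note that $\alpha_\ell$ vanishes on the edges of all cells above $\ell$ and restricts to $e_\ell+e'_\ell$ on $\ell$. Likewise $\beta_\ell$ vanishes on the edges of all cells below $\ell$ and restricts to $f_\ell+f'_\ell$ on $\ell$. Call a cochain \emph{clean} if it vanishes on the edges of all bad cells. This imposes at most $|R^n|b$ linear conditions. Clean combinations of the $\alpha_\ell$, or of the $\beta_\ell$, are cocycles.

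(1) Suppose that $\alpha$ and $\beta$ are cocycles on a closed cell $\ell$. Choose a function $\psi$ on the vertices of $\ell$ with $\delta\psi=\alpha$, and put
\[
(\alpha\cup\beta)(\ell)=\sum_{e\subset\partial\ell}\psi(\iota e)\beta(e),
\]
where $\iota e$ is the initial vertex of $e$. This does not depend on $\psi$. Suppose that the image of $z$ in $X_U$ has $t$ cells. Let $\wt z$ be the lift of this image to $X_N$, which has $mt$ cells. We bound in two ways the rank of the form $B(\alpha,\beta)=\langle\alpha\cup\beta,\wt z\rangle$ on the cocycles of $X_N$.

The chain $\wt z$ is the image of the lift $z'$ of $z$ to $Y'$, and $\partial z'$ is a sum of $mq$ edges. If $\alpha$ pulls back to a coboundary $\delta\psi$ on $Y'$, then $B(\alpha,\beta)=\sum_{e\in\partial z'}\psi(\iota e)\beta(e)$. This is zero when $\beta$ vanishes on those $mq$ edges. By \eqref{eq:H1}, $B$ has rank at most $md+mq$.

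On the other hand, a good cell $\ell''$ can contribute to $\alpha_\ell\cup\beta_{\ell'}$ only if $\ell'\leq\ell''\leq\ell$. Also $(\alpha_\ell\cup\beta_\ell)(\ell)=1$, because the four edges alternate. So if we evaluate on the good part of $\wt z$, and let $\ell$ and $\ell'$ range over the good cells of $\wt z$, we obtain a triangular matrix with ones on the diagonal. Restricting to clean combinations, we see that $B$ has rank at least $mt-b-2|R^n|b$.

Letting $b/m\to0$ gives $t\leq d+q$. This holds for every $U$, which proves (1).

(2) Choose $U$ so that $Z$ embeds in $X_U$. Its preimage $\wt Z$ in $X_N$ is full and lifts to $Y'$. Let $V$ be the span of the independent cochains $\alpha_\ell$, where $\ell$ is a good cell of $\wt Z$. Let $V_0$ consist of those elements of $V$ which restrict to coboundaries on $\wt Z$. If $Z$ has $t$ cells then, by \eqref{eq:H1},
\[
\dim V_0\geq mt-b-|R^n|b-md.
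\]

Now build $\wt Z$ by adding its closed cells from the highest to the lowest. When a good cell $\ell$ is added, the edges $f_\ell$ and $f'_\ell$ are already present, since $\wt Z$ is full. So only bad cells create components, and hence at most $b$ cells join two components. Let $\alpha_\ell$ be the highest term of a non-zero $\alpha\in V_0$, and write $\alpha=\delta\psi$ on $\wt Z$. Then $\psi$ is locally constant on the union of the cells above $\ell$, and it takes different values on $f_\ell$ and $f'_\ell$. So $\ell$ joins two components. Therefore $\dim V_0\leq b$, and letting $b/m\to0$ gives $t\leq d$.
\end{proof}

\section{One-ended closed subgroups are tame}\label{sec:tame}

In this section we keep the notation of Section~\ref{sec:chains} and prove the following. Cohomology is continuous, and $k[[K]]$ is the completed group algebra.

\begin{theorem}\label{thm:tame}
Let $K\leq\ol{G_0}$ be a topologically finitely generated closed subgroup which contains a copy of $\wh\Z$. If $H^1(K;k[[K]])=0$ then $K$ is tame.
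\end{theorem}

\begin{proof}
Put $\Lambda=k[[K]]$. A closed subgroup $S\cong\wh\Z$ of $K$ fixes no non-zero element of $\Lambda$. Indeed, view a fixed element as a $k$-valued measure on $K$. Given an open normal subgroup $K'$, choose a smaller one $K''$ with $[S\cap K':S\cap K'']$ even. Each coset of $K'$ is a union of $(S\cap K')$-orbits of cosets of $K''$. These orbits have even size, so the coset has measure zero. Every projective profinite $\Lambda$-module $P$ is a summand of a product of copies of $\Lambda$ \cite[Chapter~5]{RZ}. Hence
\begin{equation}\label{eq:van}
P^S=0\quad\text{and}\quad H^1(K;P)=0.
\end{equation}

By Proposition~\ref{prop:finite}(2), $K\backslash\wh X$ has a largest finite full subcomplex $Z$, possibly empty. Let $\Delta$ be its preimage in $\wh X$. We claim that $H_2(K'\backslash\wh X,K'\backslash\Delta)=0$ for every open normal subgroup $K'$ of $K$. A relative cycle is a finite sum of cells, by Proposition~\ref{prop:finite}(1). The union of these cells with $K'\backslash\Delta$ is full, and so is its image in $K\backslash\wh X$. The cells therefore lie in $K'\backslash\Delta$, which proves the claim.

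Let $C_2\to C_1\to C_0$ be the chain complex of the pair $(\wh X,\Delta)$. Its terms are projective $\Lambda$-modules, as $K$ acts freely. By the claim, $C_2\to C_1$ is injective, and its cokernel $P$ satisfies $\operatorname{Tor}_1^\Lambda(k[K/K'],P)=0$ for all $K'$. Every finite module embeds in a sum of copies of some $k[K/K']$, and $\operatorname{Tor}_2^\Lambda(-,P)=0$. So $\operatorname{Tor}_1^\Lambda(-,P)$ vanishes on all finite modules, and by duality so does $\operatorname{Ext}^1_\Lambda(P,-)$. Thus $P$ is projective.

We have $\wt H_0(\wh X)=H_1(\wh X)=0$. So for vertices $p$ and $q$ of $\wh X$ there is a $1$-chain with boundary $p+q$, unique modulo boundaries. Write $[p,q]$ for its image in $P$. Fix a vertex $o$. The map $g\mapsto[o,go]$ is a continuous derivation $K\to P$, so by \eqref{eq:van} it has the form $g\mapsto g\mu+\mu$. The map $\theta(p)=[o,p]+\mu$ is then $K$-equivariant, and
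\[
\theta(p)+\theta(q)=[p,q].
\]
The element $\partial\theta(p)+p\in C_0$ does not depend on $p$. It is therefore $K$-invariant, and hence zero. If $\Delta$ were empty then the augmentation of this element would be $1$. So $\Delta$ is non-empty.

After conjugating $K$, we may assume that $\Delta$ contains a vertex $p$ of $\wt X$. Let $\Delta_0$ be the component of $\Delta\cap\wt X$ containing $p$, and let $A$ be its stabiliser in $K$. Then $A\leq G_0$, and $A\backslash\Delta_0$ is a component of $Z$, so $A$ is finitely generated. As $\Delta_0$ is full, it is infinite, by Proposition~\ref{prop:finite}(2) for the trivial group. So $A$ contains an element $a$ of infinite order.

A finite path in $\Delta$ joins $p$ to $ap$, so $[p,ap]=0$. Thus $\theta(p)$ is fixed by $\ol{\langle a\rangle}\cong\wh\Z$, and $\theta(p)=0$. It follows that $[p,gp]=0$ for all $g\in K$. This means that $p+gp$ is the boundary of a $1$-chain on $\Delta$.

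Finally, $K\Delta_0$ is open and closed in $\Delta$. Map it to $K/\ol A$ by sending $g\Delta_0$ to $g\ol A$, and send the rest of $\Delta$ to an extra point. This map is continuous and is constant along each edge. It therefore takes the same value at $p$ and at $gp$, for all $g\in K$. Hence $K=\ol A$.
\end{proof}

\section{$\wh H$ is one-ended when $H$ is}\label{sec:ends}

In this section we verify the hypothesis of Theorem~\ref{thm:tame}. Throughout, $H$ is a finitely generated, torsion-free subgroup of a one-relator group with torsion.

\begin{theorem}\label{thm:ends}
If $H$ is one-ended then $H^1(\wh H;k[[\wh H]])=0$.
\end{theorem}

We deduce this from a separability theorem for modules, Proposition~\ref{prop:sep}.

\subsection{Quasiconvex subspaces}
Give $H$ a word metric. For $Q\subset H$, let $Q^{+c}$ be its $c$-neighbourhood and let $\hull(Q)$ be the union of the geodesics between points of $Q$. Hulls are uniformly quasiconvex. For $A\leq H$, a subset of $H$ is \emph{$A$-finite} if it is a union of finitely many $A$-orbits.

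Fix a free left $kH$-module $E$ of finite rank, and view its elements as finitely supported vector-valued functions on $H$. Write $E(Q)$ for those supported in $Q$. We call a subspace $S\leq E$ \emph{quasiconvex} if there is a constant $c$ such that every $s\in S$ is a sum of elements of $S$, each supported in a ball of radius $c$ centred in $\hull(\supp s)$. We write $M=E/S$, and $M(Q)$ for the image of $E(Q)$ in $M$. A module is \emph{residually finite} if its submodules of finite codimension have trivial intersection.

\begin{lemma}\label{lem:cofinite}
Let $W\leq H$ be finitely generated and let $Y$ be $W$-finite. Every $W$-submodule $L\leq E(Y)$ of finite codimension is quasiconvex.
\end{lemma}

\begin{proof}
A finite-index subgroup $W_0\leq W$ acts trivially on $E(Y)/L$. Let $s\in L$ and $y_0\in\supp s$. For each $y\in\supp s$, quasiconvexity of $W_0$ gives a sequence in $W_0y$ with bounded steps, which follows a geodesic from $y$ to a point near $y_0$. Translate the value of $s$ at $y$ along this sequence. Each step changes $s$ by an element of $L$ of bounded support. What remains at the end is an element of $L$ supported near $y_0$.
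\end{proof}

\begin{lemma}\label{lem:window}
Let $W\leq H$ be finitely generated and free, and let $\pi:H\to W$ be a $W$-equivariant nearest-point projection. Let $Y$ be $W$-finite, and let $S$ be $W$-invariant and quasiconvex. There is a constant $c$ such that, for all non-empty $Z\subset H$,
\[
M(Y)\cap M(Z)\leq M\big(Y\cap\hull(\pi Z)^{+c}\big).
\]
\end{lemma}

\begin{proof}
View $W$ as the vertex set of its Cayley tree. The subtree $T$ spanned by $\pi Z$ lies in a bounded neighbourhood of $\hull(\pi Z)$. Let $\kappa\in M(Y)\cap M(Z)$, and represent it by an element of $E(Y)$. Let $\tau$ be a component of $W\setminus T$, adjacent to $t\in T$, and let $e_1$ be the part of the representative supported in $\pi^{-1}(\tau)$. It suffices to show that the class of $e_1$ lies in $M(Y\cap B(t,c'))$, for a uniform constant $c'$.

Since $\kappa\in M(Z)$, there is $e_2$ supported in $\pi^{-1}(W\setminus\tau)$ with $e_1+e_2\in S$. A geodesic $[y,y']$ lies in a bounded neighbourhood of $[y,\pi y]\cup[\pi y,\pi y']\cup[\pi y',y']$. So each point of $\hull(\supp(e_1+e_2))$ either lies near $\tau$ or projects near $W\setminus\tau$. As $S$ is quasiconvex, $e_1+e_2=s_1+s_2$ with $s_i\in S$, where $s_1$ is supported near $\tau$ and the support of $s_2$ projects near $W\setminus\tau$. Then $e_1+s_1=e_2+s_2$ is supported in a ball $B(t,c'')$ of bounded radius.

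The class of $e_1$ therefore lies in $M(Y)\cap M(B(t,c''))$. This space is finite-dimensional, so it is contained in $M(Y\cap B(t,c'))$ for some $c'$. By $W$-invariance, $c'$ does not depend on $t$.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $W$ and $Y$ be as in Lemma~\ref{lem:window}, and suppose that $W$ is malnormal in $A\leq H$. Let $S$ be $A$-invariant and quasiconvex, and suppose that the $W$-module $M(Y)$ is residually finite. For each $v\in E\setminus S$ there is an $A$-invariant quasiconvex subspace $S'\geq S$ such that $v\notin S'$ and $E(Y)$ has finite-dimensional image in $E/S'$.
\end{lemma}

\begin{proof}
Let $\rho$ be a large number. Choose a $W$-submodule $K\leq M(Y)$ of finite codimension which meets $M(B(1,\rho))$ trivially. It then meets $M(B(w,\rho))$ trivially for all $w\in W$. Let $L$ be the preimage of $K$ in $E(Y)$, and put $S'=S+\sum_{g\in A}gL$. In the next two paragraphs all bounds are independent of $\rho$.

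Let $0\neq e\in S'$ and put $Q=\hull(\supp e)$. In $M$ we have $e=\sum_j\kappa_j$, where $0\neq\kappa_j\in g_jK$ and the cosets $g_jW\subset A$ are distinct. Thus
\[
\kappa_j\in M(g_jY)\cap M(Z_j),\qquad\text{where }Z_j=Q\cup\bigcup_{i\neq j}g_iY.
\]
Let $\pi_j$ be the projection to $g_jW$. As $W$ is quasiconvex and malnormal in $A$, the sets $\pi_j(g_iY)$ with $i\neq j$ have bounded diameter.

Choose $j$ so that $D=d(Q,g_jW)$ is maximal. Each $g_iW$ contains a point $p$ within distance $D$ of some $q\in Q$. If $\pi_jp$ were far from $\pi_jq$, then $[q,p]$ would pass near both of these points and would have length greater than $D$. So $\pi_j(Z_j)$ lies in a bounded neighbourhood of $\pi_j(Q)$. If $D$ exceeds a certain bound then $\pi_j(Q)$ has bounded diameter, and Lemma~\ref{lem:window} gives $\kappa_j=0$ provided $\rho$ is large. Hence $D$ is bounded, so every $g_iW$ passes near $Q$. It follows that $\pi_j(Z_j)$ lies near $Q$ for \emph{every} $j$. By Lemma~\ref{lem:window}, each $\kappa_j$ has a representative
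\[
l_j\in E(g_jY\cap Q^{+c}),
\]
where $c$ is independent of $e$ and $\rho$. Note that $l_j\in g_jL$.

If $e=v$ then $Q$ is a fixed finite set, so for large $\rho$ there can be no terms $\kappa_j$. As $v\notin S$, we conclude that $v\notin S'$. For general $e$, the elements $l_j\in g_jL$ and $e+\sum l_j\in S$ are all supported in $Q^{+c}$. We can decompose each of them, by Lemma~\ref{lem:cofinite} and the quasiconvexity of $S$. So $S'$ is quasiconvex.
\end{proof}

\begin{proposition}\label{prop:sep}
Let $A\leq H$ be finitely generated and let $S\leq E$ be $A$-invariant and quasiconvex. Then every finitely generated $A$-submodule of $E/S$ is residually finite.
\end{proposition}

\begin{proof}
Say that $A$ has property P if the conclusion holds for every $S$. The trivial group has P. If a finite-index subgroup of $A$ has P then so does $A$, as one sees by intersecting translates. The main step is the following claim.

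\smallskip
\emph{Suppose that $A$ acts on a tree $\T$ with one orbit of edges and without inversions. Suppose that the edge group $W$ is free and malnormal in $A$, and that the edge and vertex groups are finitely generated and have P. Then $A$ has P.}
\smallskip

Let $\Omega$ be $A$-finite and let $v\in E(\Omega)\setminus S$. We must separate $v$ from $0$ in a finite quotient of $M(\Omega)$. As $\Omega$ and $S$ are quasiconvex, $S\cap E(\Omega)$ is contained in the $A$-module generated by finitely many elements $s_1,\dots,s_m\in S$. Choose an $A$-finite set $\Omega'\supset\Omega$ containing their supports, and fix a vertex $p_0$ of $\T$. Since $A$ acts freely on $\Omega'$, we can assign equivariantly to each $y\in\Omega'$ a non-empty finite subtree $\T(y)$, such that $p_0\in\T(y)$ whenever $y$ lies in the support of $v$ or of some $s_i$. For a vertex or edge $p$ of $\T$, with stabiliser $A_p$, the set $\Omega_p=\{y:p\in\T(y)\}$ is $A_p$-finite.

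Apply Lemma~\ref{lem:fill} with $Y=\Omega_\varepsilon$, where $\varepsilon$ is an edge with stabiliser $W$, and put $M'=E/S'$. The spaces $M'(\Omega_\varepsilon)$ are finite-dimensional, for all edges $\varepsilon$. The vertex groups have P, so we can choose, equivariantly, a finite quotient $U_p$ of the $A_p$-module $M'(\Omega_p)$ for each vertex $p$, such that $M'(\Omega_\varepsilon)$ injects into $U_p$ for each edge $\varepsilon$ at $p$, and such that $v$ survives in $U_{p_0}$.

By separability there is a finite-index normal subgroup $A_0$ of $A$ such that each $A_0\cap A_p$ acts trivially on $U_p$. Our vertex and edge spaces then descend to the finite graph $A_0\backslash\T$. Embed all the vertex spaces of this graph in a single finite vector space $V$. For each edge, choose an automorphism of $V$ which takes one embedding of the edge space to the other. This defines a local system on $A_0\backslash\T$, which we trivialise over $\T$. We obtain an action of $A_0$ on $V$, and an $A_0$-equivariant family of injections $U_p\to V$ which agree on edge spaces.

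Define $\theta:E(\Omega')\to V$ on $E(\{y\})$ by passing through $U_p$, for any $p\in\T(y)$. This is well defined because $\T(y)$ is connected. The map $\theta$ is $A_0$-equivariant and $\theta(v)\neq0$. It kills $gs_i$ for all $g\in A$, because $gs_i$ is supported in $\Omega_{gp_0}$. So $\theta$ induces a map on $M(\Omega)$. Intersecting the $A$-translates of its kernel proves the claim.

The claim with $W=1$ shows that free subgroups have P. In general we induct along the chain of Proposition~\ref{prop:known}(5). It expresses $A$ as a finite graph of finitely generated groups, with free edge groups, whose vertex groups are conjugate into the next term of the chain. After passing to a subgroup of finite index, each edge group is malnormal. We then apply the claim to one edge at a time.
\end{proof}

\subsection{Coboundaries}
Now suppose that $H$ is one-ended. Let $C^0\to C^1\to C^2$ be the complex of finitely supported cochains on the Cayley complex of a finite presentation of $H$. It is exact at $C^1$, and its terms are free $kH$-modules of finite rank.

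\begin{lemma}\label{lem:push}
There is a constant $c$ such that, for each $a\in C^1$, some element of $a+\delta C^0$ is supported in $\hull(\supp\delta a)^{+c}$.
\end{lemma}

\begin{proof}
We may assume that $Q=\hull(\supp\delta a)$ is non-empty. For a vertex $y$ and a point $\xi\in\partial H$, let $I(y,\xi)$ be the sum of $a$ along a geodesic ray from $y$ to $\xi$. Two rays which fellow-travel until they are far beyond $\supp a$ are joined by a ladder of short loops. If the rays stay sufficiently far from $Q$, then $a$ sums to zero on each loop. So, for such rays, $I(y,\xi)$ is independent of the ray and locally constant in $\xi$. Moreover $I(y,\xi)+I(y',\xi)=a(e)$ if an edge $e$ joins $y$ to $y'$.

Call $\xi$ \emph{$t$-outward at $y$} if the rays from $y$ to $\xi$ stay at distance at least $d(y,Q)-t$ from $Q$. Let $o\in Q$ be nearest to $y$. Up to a bounded change in $t$, the condition says that the Gromov product $(y|\xi)_o$ is at least $d(o,y)-t$. In particular, $t_0$-outward points exist at every $y$, for some uniform $t_0$. The visual metrics on $\partial H$ are linearly connected \cite{BK}: any two points lie in a connected set whose diameter is at most a constant multiple of their distance. So for each $t$ there is $t'$ such that any two $t$-outward points lie in a connected set of $t'$-outward points.

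Consequently, for fixed $t$ and for $d(y,Q)$ larger than a uniform constant, $I(y,\xi)$ takes the same value $\psi(y)$ at all $t$-outward points $\xi$. We take $t$ large enough that a $t_0$-outward point at $y$ is $t$-outward at each neighbour of $y$. Put $\psi(y)=0$ at the remaining vertices. Then $\delta\psi=a$ outside a bounded neighbourhood of $Q$. Also $\psi$ has finite support, since outward rays from distant vertices miss $\supp a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
The group $H^1(\wh H;k[[\wh H]])$ is the middle cohomology of the completed complex $\wh C^0\to\wh C^1\to\wh C^2$. Let $L\leq C^1$ be a submodule of finite codimension containing $\delta C^0$. By Lemmas~\ref{lem:push} and~\ref{lem:cofinite}, $\delta L$ is quasiconvex in $C^2$. So $C^2/\delta L$ is residually finite, by Proposition~\ref{prop:sep}. The finite module $C^1/L$ embeds in it. Hence there is a finite quotient $U$ of $C^2$ such that the composite $C^1\to C^2\to U$ has kernel exactly $L$. Every cocycle in $\wh C^1$ therefore lies in the closure of $L$. The intersection of these closures, over all $L$, is $\delta\wh C^0$.
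\end{proof}

\section{Intersections of one-ended subgroups}\label{sec:rigid}

In this section $G$ is rigid, and $\Gamma\leq G$ is a torsion-free subgroup of finite index which acts geometrically on a CAT(0) cube complex $X$. We prove the following.

\begin{theorem}\label{thm:flex}
Every infinite, finitely generated subgroup $D\leq\Gamma$ is commensurable with an intersection of finitely many finitely generated one-ended subgroups of $\Gamma$.
\end{theorem}

The group $G$ is one-ended. It is not virtually Fuchsian, since a cocompact, virtually Fuchsian group with infinite abelianisation splits over a two-ended subgroup. By Bowditch's theorem \cite{Bo}, $\partial X$ has no local cut points. Mackay \cite{Ma} showed that each visual metric $\varrho$ on $\partial X$ is then \emph{annularly linearly connected}. That is, there is $L\geq1$ such that any two points $\zeta$ with $s\leq\varrho(p,\zeta)\leq2s$ are joined by an arc on which $s/L\leq\varrho(p,\cdot)\leq2Ls$. Also, $\partial X$ is path-connected.

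\begin{lemma}\label{lem:holes}
For each $\xi\in\partial X\setminus\partial D$ there is a finitely generated one-ended subgroup $H\leq\Gamma$ with $\partial D\subset\partial H$ and $\xi\notin\partial H$.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the geodesic lines with both ends in $\partial D$. Fix $o\in Z$ and a visual metric with $\varrho(\zeta,\zeta')\asymp e^{-\epsilon(\zeta|\zeta')_o}$. Let $T$ be a large number, to be chosen below.

The ray from $o$ to $\xi$ crosses infinitely many hyperplanes, and these converge to $\xi$. So it crosses a hyperplane $h$ with $d(h,Z)>T$. Let $W$ be the subgroup of $\Gamma$ preserving $h$ and its sides. The set of $\gamma\in\Gamma\setminus W$ with $d(\gamma h,h)\leq T$ is a finite union of double cosets $WfW$. The set of $\gamma$ with $d(\gamma h,Z)\leq T$ is a finite union of double cosets $DfW$. Both sets are closed in the profinite topology and miss $1$, so both miss some finite-index subgroup $\Gamma_0$.

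Let $\Omega$ be the closure of the component of $X\setminus\Gamma_0h$ which contains $Z$. It is convex, its stabiliser $H_0$ in $\Gamma_0$ acts on it cocompactly, and $\xi\notin\partial\Omega=\partial H_0$. Let $h_1,h_2,\dots$ be the hyperplanes bounding $\Omega$, listed so that $d_j=d(o,h_j)$ is non-decreasing. Let $U_j$ be the open set of points of $\partial X$ whose rays from $o$ cross $h_j$. Then $\partial\Omega=\partial X\setminus\bigcup_jU_j$.

Put $r_j=e^{-\epsilon d_j}$. There is a constant $c$, independent of $T$, such that
\begin{equation}\label{eq:holes}
\operatorname{diam}U_j\leq cr_j,\qquad
\varrho\big(U_j,\ \partial D\cup U_1\cup\dots\cup U_{j-1}\big)\geq c^{-1}e^{\epsilon T/2}r_j.
\end{equation}
The first inequality holds because half-spaces are convex. For the second, suppose that the ray to $\zeta\in\partial D\cup U_1\cup\dots\cup U_{j-1}$ fellow-travels a ray to $U_j$ until time $d_j-s$, where $s\geq0$. At time $d_j$ it is within $2s+O(1)$ of $h_j$. It is also within $O(1)$ of $Z$ or of the half-space beyond some $h_i$ with $i<j$. These sets are further than $T$ from $h_j$, so $2s\geq T-O(1)$.

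Choose $T$ so that $c^{-1}e^{\epsilon T/2}>4L^2c$, and let $\eta,\eta'\in\partial D$. We show by induction that some path from $\eta$ to $\eta'$ misses $U_1\cup\dots\cup U_j$. Take a path which misses $U_1\cup\dots\cup U_{j-1}$ and meets $U_j$. Let $p\in U_j$ and $s=2Lcr_j$. By \eqref{eq:holes} the ends of the path lie outside the closed ball $B(p,s)$. Replace the part of the path between its first and last points in this ball by an arc on which $s/L\leq\varrho(p,\cdot)\leq2Ls$. By \eqref{eq:holes} the new path misses $U_1\cup\dots\cup U_j$.

A nested intersection of continua is connected, so $\partial D$ lies in a single component of $\partial H_0$. This component has more than one point. It is therefore the limit set of a conjugate $H$ of a one-ended factor in the Grushko decomposition of $H_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
If $\partial D=\partial X$ then $D$ is commensurable with $\Gamma$. Otherwise, let $\xi$ and $H$ be as in Lemma~\ref{lem:holes}. For quasiconvex subgroups we have $\partial(A\cap B)=\partial A\cap\partial B$, and subgroups with the same limit set are commensurable. So $H\cap D$ has finite index in $D$, and $H$ has finitely many $D$-conjugates. The complement of the intersection of their limit sets is a $D$-invariant open neighbourhood of $\xi$. As $D$ acts cocompactly on $\partial X\setminus\partial D$, finitely many such neighbourhoods cover this set. The intersection of the corresponding subgroups has limit set $\partial D$.
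\end{proof}

\section{Assembling the proof of Theorem~\ref{thm:A}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $G'_0\leq G'$ be as in Section~\ref{sec:chains}. Choose $\Gamma\leq G$ as in Section~\ref{sec:rigid}, small enough that $\phi(\ol\Gamma)\leq\ol{G'_0}$. If $H\leq\Gamma$ is finitely generated and one-ended then $\phi(\ol H)\cong\wh H$ is tame, by Theorems~\ref{thm:tame} and~\ref{thm:ends}. So by Theorem~\ref{thm:flex} and Lemmas~\ref{lem:approx} and~\ref{lem:coset}, every infinite, finitely generated $D\leq\Gamma$ is commensurable with a subgroup $D'\leq\Gamma$ such that $\phi(\ol{D'})$ is tame.

For $u\in G$ of infinite order, put
\[
\mathcal N(u)=\big\{gG'\in\wh{G'}/G'\ :\ gG'g^{-1}\cap\phi\big(\ol{\langle u\rangle}\big)\text{ is infinite}\big\}.
\]
This set is unchanged if $u$ is replaced by a non-trivial power, and
\begin{equation}\label{eq:equiv}
\mathcal N(\gamma u\gamma^{-1})=\phi(\gamma)\,\mathcal N(u)\qquad(\gamma\in G).
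\end{equation}
Call two elements of infinite order \emph{independent} if they have no non-trivial power in common. Let $u_1,u_2,u_3$ be pairwise independent. We claim that $\mathcal N(u_1)\cap\mathcal N(u_2)$ is a single point, and that this point lies in $\mathcal N(u_3)$.

After passing to powers, the $u_i$ freely generate a subgroup of $\Gamma$. Let $D_i=\langle u_j:j\neq i\rangle$ and $K_i=\phi(\ol{D_i'})$. If $\{i,j,l\}=\{1,2,3\}$ then $K_i\cap K_j$ is commensurable with $\phi(\ol{\langle u_l\rangle})$, by Lemma~\ref{lem:approx}. Likewise $K_1\cap K_2\cap K_3=1$. By Lemma~\ref{lem:helly}, after conjugating $\phi$ we have $K_i=\ol{A_i}$ for finitely generated subgroups $A_i\leq G'$. Put $B_l=A_i\cap A_j$, so that $K_i\cap K_j=\ol{B_l}$. Each $B_l$ is infinite, so the trivial coset $G'$ lies in all three sets $\mathcal N(u_l)$.

Now suppose that $gG'\in\mathcal N(u_l)$. Then $gbg^{-1}\in\ol{B_l}$ for some $b\in G'$ of infinite order. By Lemma~\ref{lem:coset}, $g\in\ol{B_l}f\ol{\langle b\rangle}$ for some $f\in G'$. Then $fbf^{-1}\in\ol{B_l}$, so $f\ol{\langle b\rangle}\subset\ol{B_l}f$ and $g\in\ol{B_l}G'$. Hence, if $gG'\in\mathcal N(u_1)\cap\mathcal N(u_2)$, we can write $g=y_1f_1=y_2f_2$ with $y_l\in\ol{B_l}$ and $f_l\in G'$. As $B_1\cap B_2=1$, the equation $y_1f_1=y_2f_2$ has at most one solution with $y_l\in B_l$. By Lemma~\ref{lem:approx}, $y_1\in B_1$, and so $g\in G'$. This proves the claim.

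Every independent pair extends to an independent triple, so we may write $c(u_1,u_2)$ for the point $\mathcal N(u_1)\cap\mathcal N(u_2)$. The claim shows that $c(u_1,u_2)=c(u_1,u_3)$. Given two independent pairs, we can find a third whose members are independent of all four elements. It follows that $c$ is constant, say with value $gG'$. By \eqref{eq:equiv}, $\phi(G)$ fixes this coset, which means that $\phi(G)\leq gG'g^{-1}$.

Any coset with this last property lies in every $\mathcal N(u)$, so the coset is unique. If $\phi$ is an isomorphism then $g^{-1}\phi(G)g$ is a dense, finitely generated subgroup of $G'$. It equals $G'$, by Proposition~\ref{prop:known}(3).
\end{proof}

\section{Two applications}\label{sec:app}

\p{Outer automorphisms and finite quotients}
We first deduce Corollary~\ref{cor:B}.

\begin{proof}[Proof of Corollary~\ref{cor:B}]
(1) By Theorem~\ref{thm:A}, every automorphism of $\wh G$ is the product of an inner automorphism and an automorphism of $G$. The uniqueness statement, for $\phi$ the identity, shows that $G$ is its own normaliser in $\wh G$. So $\out(G)\to\out(\wh G)$ is an isomorphism. This group is both countable and profinite, so it is finite. For a one-ended two-generator group $G$ with $\out(G)$ finite, Logan proved that $\out(G)$ embeds in the dihedral group of order $8$ or $12$ \cite[Theorem~A]{Lo}.

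(2) Let $G'$ be a residually finite one-relator group with the same finite quotients as $G$, so that $\wh{G'}\cong\wh G$. The first $L^2$-Betti number is a profinite invariant of finitely presented, residually finite groups \cite{BCR}. By \cite{DL} it equals $r-1-1/n$ for $G$, whereas it is an integer for a torsion-free or finite one-relator group. So $G'$ is a one-relator group with torsion, and Theorem~\ref{thm:A} gives $G\cong G'$.
\end{proof}

\p{One-ended subgroups}
Finally we prove Theorem~\ref{thm:C}, in which neither group is assumed to be rigid.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $H\leq G$ be finitely generated and one-ended, and put $K=\phi(\ol H)$. By Theorems~\ref{thm:tame} and~\ref{thm:ends}, after a conjugation $K$ has an open normal subgroup $\ol A$, where $A\leq G'_0$ is finitely generated and $H^1(\ol A;k[[\ol A]])=0$. By Lemma~\ref{lem:coset}, $K\subset\ol AG'\ol A$. Hence $K$ is the closure of $H'=K\cap G'$, which contains $A$ with finite index.

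The group $A$ is not cyclic, as $H^1(\wh\Z;k[[\wh\Z]])\neq0$. Suppose that $A=A_1*A_2$ non-trivially, and consider the derivation which is zero on $A_1$ and is $a\mapsto a-1$ on $A_2$. It is not inner, because neither $\ol{A_1}$ nor $\ol{A_2}$ fixes a non-zero element of $k[[\ol A]]$. This is a contradiction. So $A$ and $H'$ are one-ended.

If two infinite, finitely generated subgroups of $G'$ have conjugate closures then, by Lemma~\ref{lem:coset}, they are conjugate in $G'$. So the conjugacy class of $H'$ is determined by that of $H$. The same construction for $\phi^{-1}$ gives the inverse correspondence.
\end{proof}

\end{document}
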